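# Minimax estimation of a multivariate diffusion matrix from one path on a fixed time interval

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines how accurately the diffusion matrix of a $d$-dimensional diffusion, $d\ge2$, can be estimated along its trajectory from $n$ observations on a fixed time interval. The matrix is assumed to be elliptic and Hölder of order $s\ge1$, and the drift to be bounded. In root mean square, the minimax rate is $n^{-s/(2s+2)}$ for every $d\ge3$ and $(n\log n)^{-s/(2s+2)}$ for $d=2$. In uniform loss, the minimax rate carries a logarithmic factor whose exponent is a harmonic sum. For integer $s\le d$, this rate is
$$n^{-s/(2s+2)}(\log n)^{1/2+1/3+\cdots+1/(s+1)}.$$
Corresponding uniform rates are obtained for noninteger $s$ and for all partial derivatives. For $s>d$, they are determined up to a power of $\log n$. The estimators are explicit, and neither recurrence nor ergodicity is assumed.

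## 1. Introduction

High-frequency observations on a bounded time interval are informative about the diffusion matrix of a stochastic differential equation, whatever the long-run behavior of the process. For parametric models, this is well understood in every dimension; see Genon-Catalot and Jacod [11]. The nonparametric minimax theory for a single path on a fixed interval has been developed in dimension one, where it rests on local time. This paper treats dimensions $d\ge2$.

### 1.1. Background

For scalar diffusions, Florens-Zmirou [9] and Jacod [15] studied kernel estimators. Hoffmann [13] obtained the minimax rate $n^{-s/(2s+1)}$ on regions where the local time is bounded below; see also Ella-Mintsa [7].

For multivariate diffusions, kernel estimators were studied by Brugière [6] and, under Harris recurrence, by Bandi and Moloche [4]. The closest minimax result is due to Hoffmann and Ray [14]. They obtained the $L^2$ rate $n^{-s/(2s+d)}$ for the scalar diffusivity of a stationary reflected diffusion, when the time horizon tends to infinity and $s$ is sufficiently large. Neural network estimators are considered by Gloter and Yoshida [12] and, for many independent paths, in [17].

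On a fixed interval and in dimension $d\ge2$, there is no local time at points. Indeed, Brownian motion almost surely misses any prescribed point other than its origin. The natural target is therefore the diffusion matrix *at the points visited by the path*, that is, the spot covariance.

Estimators that treat spot covariance as a general semimartingale converge at rate $n^{-1/4}$, with logarithmic losses in uniform norm; see Aït-Sahalia and Jacod [2], Chapter 8, and Fan and Wang [8]. They do not exploit smooth dependence on the state. To our knowledge, the optimal rates under such dependence have not been determined for any $d\ge2$.

### 1.2. Optimal rates along the path

We find that the polynomial order of the minimax rate is $n^{-s/(2s+2)}$ for all $d\ge2$. This is faster than $n^{-1/4}$ whenever $s>1$. The exponent reflects the fact that a Brownian path has dimension two, as in regression on a low-dimensional manifold (Bickel and Li [5]). A Brownian path nevertheless differs from a smooth surface in three ways.

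First, the path determines derivatives in all $d$ directions. Every partial derivative of order $j<s$ can be estimated at rate $n^{-(s-j)/(2s+2)}$, up to logarithms.

Second, the uniform rate is not the rate $(\log n/n)^{s/(2s+2)}$ of two-dimensional regression (Stone [21]). The exponent of the logarithm is a harmonic sum, which grows like $\log s$. It is caused by rare excursions through a sequence of narrowing, mutually perpendicular tubes.

Third, the frequent returns of a planar path improve the average rate by a logarithmic factor when $d=2$.

Several ingredients have antecedents. Controlling derivatives through the roughness of a path is the principle behind the lemma of Norris [19]. The median device goes back to Nemirovsky and Yudin [18]. The tube widths follow the same balance as the Agmon-type distance for Schrödinger operators in Shen [20]. Our least favorable models are reducible diffusions in the sense of Aït-Sahalia [1]. For average loss, we combine multiscale online regression, as in Gaillard and Gerchinovitz [10], with the ridge regression identity of Zhdanov and Kalnishkan [23]. The matching lower bound is a weighted version of Assouad's method [3].

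Section 2 introduces the model. Section 3 constructs the estimator for uniform loss, and Section 4 establishes its optimality. Section 5 treats average loss, and Section 6 concludes. Appendix A contains auxiliary estimates. The theorems are proved in Appendix B.

## 2. The model and the estimation problem

Let $d\ge2$, and consider
$$dX(t)=b(X(t))\,dt+a(X(t))^{1/2}\,dW(t),\qquad X(0)=0,\tag{2.1}$$
where $W$ is a standard Brownian motion in $\mathbb R^d$. We observe $X_i=X(i/n)$ for $0\le i\le n$. Write $\mathcal F_i$ for the history up to time $i/n$.

Fix $s\ge1$ and $L\ge2$, and put $k=\lceil s\rceil-1$.

**Assumption 1.** The matrix $a(x)$ is symmetric and satisfies $a(x)\ge L^{-1}I$. The drift is Borel measurable and satisfies $|b(x)|\le L$.

**Assumption 2.** Every entry $f$ of $a$ satisfies $|\partial^\beta f|\le L$ for $|\beta|\le k$, and
$$|\partial^\beta f(x)-\partial^\beta f(y)|\le L|x-y|^{s-k}\qquad\text{for }|\beta|=k.$$

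Let $\mathcal P$ be the class of pairs $(a,b)$ satisfying these assumptions. Positive constants $c,C$, and the meaning of "large $n$", depend only on $(d,s,L)$. We write $\mathbb B(x,r)$ for an open Euclidean ball.

Equation (2.1) has a unique weak solution, which is a Markov process [22]. By Theorem 1.2(i) of Menozzi, Pesce and Zhang [16], specialized to bounded drift, its transition density satisfies
$$c\,t^{-d/2}e^{-C|x-y|^2/t}\le p_t(x,y)\le C\,t^{-d/2}e^{-c|x-y|^2/t},\qquad 0<t\le1.\tag{2.2}$$
The exponential martingale inequality gives, from any starting point,
$$\mathbb P_x\Big(\sup_{v\le t}|X(v)-x|>Lt+z\Big)\le 2d\,e^{-cz^2/t}.\tag{2.3}$$
In particular, increments over time $t\le1$, divided by $\sqrt t$, have uniformly bounded moments of every order.

We estimate one entry $f=a_{pq}$ at a time, using the responses
$$Y_i=n(X_{i+1}-X_i)_p(X_{i+1}-X_i)_q.$$
Since $a$ is Lipschitz and $b$ is bounded, Itô's formula and (2.3) yield
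$$\big|\mathbb E[Y_i\mid\mathcal F_i]-f(X_i)\big|\le Cn^{-1/2},\qquad \mathbb E[Y_i^2\mid\mathcal F_i]\le C.\tag{2.4}$$

An estimator is a collection of measurable functions $\widehat f_i^{\,\beta}$ of the data. For $0\le j\le k$, its uniform loss of order $j$ is
$$\mathcal E_j=\max_f\ \max_{|\beta|=j}\ \max_{0\le i\le n}\big|\widehat f_i^{\,\beta}-\partial^\beta f(X_i)\big|,$$
where $f$ runs over the entries of $a$.

## 3. A recursive estimator for the diffusion matrix and its derivatives

### 3.1. Basic setup and notation

For integers $0\le j\le m\le k$, define
$$\kappa(j,m)=\frac{s-m}{s+1}+\sum_{l=j+2}^{m+1}\frac1l,\qquad
\psi_n(j,m)=n^{-\frac{s-j}{2s+2}}(\log n)^{(j+1)\kappa(j,m)}.\tag{3.1}$$
Given $m$ and an integer $\Lambda\ge1$, introduce the scales
$$\rho_j=n^{-\frac1{2s+2}}\Lambda^{-\kappa(j,m)},\qquad R_j=\Lambda\rho_j,\qquad \varepsilon_j=n^{-1/2}\rho_j^{-j-1}.\tag{3.2}$$
They satisfy $\rho_{j+1}=\Lambda^{1/(j+2)}\rho_j$, so $\rho_j$ and $R_j$ increase with $j$. Direct substitution gives
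$$\varepsilon_j=R_j\,\varepsilon_{j+1}\quad(j<m),\qquad \varepsilon_m=R_m^{\,s-m}.\tag{3.3}$$
If $\Lambda\asymp\log n$, then $\varepsilon_j\asymp\psi_n(j,m)$.

These scales have the following meaning. A time block of length $\rho_j^2$ estimates derivatives of order $j$ with error of order $\varepsilon_j$, with high constant probability. About $\log n$ such blocks are needed to make failure polynomially unlikely. During these blocks, the path can travel a distance of order $R_j$. Transporting an estimate over this distance, using estimated higher derivatives, costs $R_j\varepsilon_{j+1}$. Relation (3.3) balances the two errors.

### 3.2. Construction of the estimator

Consider a block of $N$ steps starting at index $i$. Put
$$r=\sqrt{N/n},\qquad Z_l=\frac{X_{i+l}-X_i}{r},\qquad U(z)=\Big(\frac{z^\beta}{\beta!}\Big)_{|\beta|\le k},$$
and define
$$\Gamma=\frac1N\sum_{l=0}^{N-1}U(Z_l)U(Z_l)^{\mathsf T},\qquad
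T^\beta=r^{-|\beta|}\Big(\Gamma^{-1}\frac1N\sum_{l=0}^{N-1}U(Z_l)Y_{i+l}\Big)_\beta.\tag{3.4}$$
Set $T^\beta=0$ if $\Gamma$ is singular.

Now use (3.2) with $m=k$ and $\Lambda=2\lceil5\log n\rceil+1$.

**Algorithm.** For each index $i$, and for $j=k,k-1,\dots,0$ in this order:

1. Choose deterministically $\Lambda$ consecutive blocks of $N_j=\lceil n\rho_j^2\rceil$ steps. Their union must lie in $\{0,\dots,n\}$ and contain $i$. This is possible for large $n$.
2. Let $x_g$ be the first observation of block $g$, and let $T_g^\beta$ be its estimate (3.4).
3. For $|\beta|=j$, let $\widehat f_i^{\,\beta}$ be the projection onto $[-L,L]$ of
$$\operatorname*{median}_{1\le g\le\Lambda}\Big\{T_g^\beta-\sum_{1\le|\gamma|\le k-j}\widehat f_i^{\,\beta+\gamma}\,\frac{(x_g-X_i)^\gamma}{\gamma!}\Big\}.\tag{3.5}$$

### 3.3. Convergence of the estimator

**Theorem 1.** *Let $d\ge2$ and $s\ge1$. For large $n$ and every $0\le j\le k$, the estimator above satisfies*
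$$\sup_{\mathcal P}\mathbb P\big(\mathcal E_j>C\psi_n(j,k)\big)\le Cn^{-2},\qquad
\sup_{\mathcal P}\mathbb E\,\mathcal E_j\le C\psi_n(j,k).$$

*Proof.* See Appendix B.1. ∎

## 4. Optimality in uniform loss

**Theorem 2.** *Let $d\ge2$, $s\ge1$ and $0\le j\le k$. Put $j'=\max(j,1)$ and $m=\min(k,\,d+j'-2)$. For large $n$,*
$$\inf_{\text{estimators}}\ \sup_{\mathcal P}\ \mathbb P\big(\mathcal E_j\ge c\,\psi_n(j,m)\big)\ge\frac12.$$
*Consequently, if $s\le d+j'-1$, then*
$$\inf_{\text{estimators}}\ \sup_{\mathcal P}\ \mathbb E\,\mathcal E_j\asymp\psi_n(j,k).$$

*Proof.* See Appendix B.2. ∎

The power of $n$ is thus exact for all $d$, $s$ and $j$. The power of $\log n$ is exact for all $j$ when $s\le d$, and always for the highest derivative $j=k$. For example, in every dimension $d\ge3$ the minimax uniform rates are as follows.

| | Matrix | First derivatives | Second derivatives |
|---|---|---|---|
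| $s=1$ | $n^{-1/4}(\log n)^{1/2}$ | | |
| $s=2$ | $n^{-1/3}(\log n)^{5/6}$ | $n^{-1/6}(\log n)^{2/3}$ | |
| $s=3$ | $n^{-3/8}(\log n)^{13/12}$ | $n^{-1/4}(\log n)^{7/6}$ | $n^{-1/8}(\log n)^{3/4}$ |

For $j=0$, the lower bound uses perturbations of $a$ that are locally proportional to $y_1y_2\cdots y_m$. The path enters along a line where this monomial vanishes to order $m$. It turns onto a line where the order is $m-1$, continues in this way until it reaches a point where the perturbation is large, and then retraces its route. The excursion reveals little about the perturbation, and it occurs at many sites.

## 5. Average loss and sequential estimation

For $0<h\le1$, define
$$G(h)=\begin{cases}h^2\{1+\log(1/h)\},&d=2,\\ h^2,&d\ge3.\end{cases}$$
This is the order of the expected time spent in a cube of side $h$ during the unit of time after it is hit. Let $h_n$ be the unique solution of
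$$n\,h_n^{2s}\,G(h_n)=1.\tag{5.1}$$

Choose $J$ with $2^{-J}\le h_n<2^{1-J}$. For each half-open dyadic cube $Q$ of side $2^{-l}$, $0\le l\le J$, with center $x_Q$, put
$$\phi_{Q,\beta}(x)=2^{-ls}\big(2^l(x-x_Q)\big)^\beta\,\mathbf 1_Q(x),\qquad|\beta|\le k.$$
The vector $\phi(x)$ has finitely many nonzero coordinates, and $|\phi(x)|\le C$. For each entry of $a$, define
$$\widetilde f_i=\vartheta_i\cdot\phi(X_i),\qquad
\vartheta_i=\operatorname*{argmin}_{\vartheta}\Big\{|\vartheta|^2+\sum_{l<i}\big(Y_l-\vartheta\cdot\phi(X_l)\big)^2\Big\}.\tag{5.2}$$
This estimator uses only $X_0,\dots,X_i$.

**Theorem 3.** *For every $d\ge2$ and $s\ge1$,*
$$\inf_{\widehat a}\ \sup_{\mathcal P}\ \mathbb E\,\frac1n\sum_{i=0}^{n-1}\|\widehat a_i-a(X_i)\|^2\asymp h_n^{2s}\asymp
\begin{cases}(n\log n)^{-s/(s+1)},&d=2,\\ n^{-s/(s+1)},&d\ge3.\end{cases}$$
*Here $\|\cdot\|$ is the Frobenius norm, and the infimum is over all estimators based on the full sample. The sequential estimator (5.2) attains this rate.*

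*Proof.* See Appendix B.3. ∎

## 6. Concluding remarks

On a fixed time interval, the polynomial rate for estimating a diffusion matrix along the path is the same in all dimensions $d\ge2$. We have determined the average rate for every $s\ge1$, and the uniform rates, including their logarithmic factors, for $s\le d$.

The uniform result is incomplete when $s>d+j'-1$. The tube construction then runs out of perpendicular directions, and Theorems 1 and 2 differ by a power of $\log n$. We do not know the exact power in that range. Our estimators also require knowledge of $s$, and we have not considered observation noise.

## Appendix A: Auxiliary estimates

### A.1. Estimation on one block

**Lemma 1.** *There is a constant $N_0$ such that, for $N_0\le N\le n-i$, the estimates (3.4) satisfy*
$$\mathbb P\Big(|T^\beta-\partial^\beta f(X_i)|\le Cr^{-|\beta|}(N^{-1/2}+r^s)\text{ for all }|\beta|\le k\ \Big|\ \mathcal F_i\Big)\ge0.9.$$

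*Proof.* All probabilities and expectations are conditional on $\mathcal F_i$. We first bound $\Gamma$ from below.

Let $\nu$ be the dimension of $U$. Take $N_0=\nu+1$, and put $N'=\lfloor N/(\nu+1)\rfloor\ge cN$. For $0\le l<N'$, let $V_l$ be the square matrix with rows
$$U(Z_{l+N'})^{\mathsf T},\ U(Z_{l+2N'})^{\mathsf T},\ \dots,\ U(Z_{l+\nu N'})^{\mathsf T}.$$
By the Markov property, (2.2) and (2.3), the vector $(Z_{l+N'},\dots,Z_{l+\nu N'})$ has a density bounded by $C$ and a second moment bounded by $C$.

The monomials in $U$ are linearly independent. Hence $\det[U(z_1),\dots,U(z_\nu)]$ is a nonzero polynomial, and its zero set has Lebesgue measure zero. On any fixed ball, the measure of the set where the smallest singular value is below $t$ therefore tends to zero with $t$. Choosing first a large ball and then a small $t$, we obtain $c>0$ such that
$$\mathbb P\big(\lambda_{\min}(V_l^{\mathsf T}V_l)<c\big)\le1/40.$$
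By Markov's inequality, with probability at least $0.95$, at least half of the matrices satisfy $V_l^{\mathsf T}V_l\ge cI$. They use disjoint sets of indices in $\{0,\dots,N-1\}$. On this event,
$$\Gamma\ge\frac1N\sum_lV_l^{\mathsf T}V_l\ge cI.$$

Let $\vartheta_\beta=r^{|\beta|}\partial^\beta f(X_i)$. By Taylor's formula and (2.4),
$$Y_{i+l}-U(Z_l)\cdot\vartheta=\xi_l+O\big(r^s|Z_l|^s+n^{-1/2}\big),$$
where the $\xi_l$ are martingale differences with bounded conditional variances. The moment bounds on $Z_l$ give
$$\mathbb E\Big|\frac1N\sum_lU(Z_l)\big(Y_{i+l}-U(Z_l)\cdot\vartheta\big)\Big|^2\le C(N^{-1}+r^{2s}).$$
Thus, with probability at least $0.95$, this vector has norm at most $C(N^{-1/2}+r^s)$. Intersecting the two events proves the lemma. ∎

### A.2. Local deformations of Brownian motion

Fix a smooth function $\chi$ that equals one on $\mathbb B(0,1)$ and is supported in $\mathbb B(0,2)$. Fix also a polynomial $P$, which in each application is determined by $d$, $s$ and $j$.

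Let $R\le1$, and let $\mathcal W$ be a set of points, called sites, at distance at least $10R$ from each other and from the origin. For $\theta\in\{0,1\}^{\mathcal W}$ and a small constant $\alpha>0$, put
$$u_w(x)=\alpha R^{s+1}(P\chi)\Big(\frac{x-w}{R}\Big),\qquad
u_\theta=\sum_w\theta_wu_w,\qquad
\Psi_\theta(x)=x+u_\theta(x)e_1.\tag{A.1}$$
Let $B$ be a standard Brownian motion, and write $B_i=B(i/n)$. For a function $u$, define
$$\ell_u(x,y)=\big(1+\partial_1u(y)\big)\exp\Big\{-n(y-x)_1\big(u(y)-u(x)\big)-\frac n2\big(u(y)-u(x)\big)^2\Big\}.$$

**Lemma 2.** *For sufficiently small $\alpha$, the following statements hold for all $R$ and $\theta$.*

1. *We have $|\nabla u_\theta|\le1/2$. The map $\Psi_\theta$ is a diffeomorphism with a $2$-Lipschitz inverse, and it maps each ball $\mathbb B(w,2R)$ onto itself.*
2. *The process $X=\Psi_\theta^{-1}(B)$ has the law of (2.1) for a pair $(a_\theta,b_\theta)\in\mathcal P$. Moreover,*
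$$(a_\theta)_{11}=\frac{1+\sum_{p\ge2}(\partial_pu_\theta)^2}{(1+\partial_1u_\theta)^2},\qquad
\big|\partial^\beta\big((a_\theta)_{11}-1+2\partial_1u_\theta\big)\big|\le CR^{2s-|\beta|}\tag{A.2}$$
*for $|\beta|\le k$.*
3. *The likelihood of the observations, relative to sampled Brownian motion, is $\prod_{i<n}\ell_{u_\theta}(X_i,X_{i+1})$.*

*Proof.* The supports of the $u_w$ are disjoint, and $|\nabla u_\theta|\le C\alpha R^s$. For small $\alpha$, the map $\Psi_\theta$ is therefore a diffeomorphism with a $2$-Lipschitz inverse. It fixes every point outside the balls $\mathbb B(w,2R)$, including their boundaries, so it preserves each ball.

Itô's formula gives
$$a_\theta=(D\Psi_\theta)^{-1}(D\Psi_\theta)^{-\mathsf T},\qquad
b_\theta=\tfrac12(\Delta\Psi_\theta^{-1})\circ\Psi_\theta.$$
Thus $|b_\theta|\le C\alpha R^{s-1}$, and $|\partial^\beta(a_\theta-I)|\le C\alpha R^{s-|\beta|}$ for $|\beta|\le k+1$. Increments of derivatives of order $k$ are consequently bounded by
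$$C\alpha\min\big(R^{s-k},\,R^{s-k-1}|x-y|\big)\le C\alpha|x-y|^{s-k}.$$
This proves membership in $\mathcal P$ for small $\alpha$.

Inverting $I+e_1\nabla u_\theta^{\mathsf T}$ gives the identity in (A.2). The bound in (A.2) follows from the chain rule, since $(a_\theta)_{11}-1+2\partial_1u_\theta$ is a smooth function of $\nabla u_\theta$ that vanishes to second order at zero. The last statement is the change of variables formula. ∎

**Lemma 3.** *Let $u$ be smooth, with $|\nabla u|\le1/2$. Let $B$ start at any point, and put $\zeta_i=B_{i+1}-B_i$ and $\mathcal L=\prod_{i<N}\ell_u(B_i,B_{i+1})$. Then*
$$\mathbb P\big(\mathcal L\notin[\tfrac14,4]\big)\le C\sum_{i<N}\mathbb E\Big[(1+n|\zeta_i|^2)\sup_{[B_i,B_{i+1}]}|\nabla u|^2\Big],$$
*where the supremum is over the line segment.*

*Proof.* Since $\mathbb E\mathcal L=1$,
$$\mathbb P\big(\mathcal L\notin[\tfrac14,4]\big)\le4\,\mathbb E(\sqrt{\mathcal L}-1)^2=8\big(1-\mathbb E\sqrt{\mathcal L}\big)\le-4\,\mathbb E\log\mathcal L.$$
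Let $y=x+\zeta$, where $\zeta\sim N(0,I/n)$. Gaussian integration by parts gives
$$\mathbb E\big[n\,(e_1\cdot\zeta)\big(u(y)-u(x)\big)\big]=\mathbb E\,\partial_1u(y).$$
Therefore
$$-\mathbb E\log\ell_u(x,y)=\mathbb E\big[\partial_1u(y)-\log(1+\partial_1u(y))\big]+\frac n2\,\mathbb E\big(u(y)-u(x)\big)^2.$$
Apply the inequality $t-\log(1+t)\le t^2$ for $|t|\le1/2$ and the mean value theorem, and sum over the steps. ∎

### A.3. Sequential ridge regression

The following lemma is a consequence of the identity in [23], whose short proof is included.

**Lemma 4.** *Let $\phi_i$ be $\mathcal F_i$-measurable, finitely supported vectors with $|\phi_i|\le C$. Let $\mu_i=\mathbb E[Y_i\mid\mathcal F_i]$, and put*
$$A_i=I+\sum_{l<i}\phi_l\phi_l^{\mathsf T},\qquad
\widetilde Y_i=\phi_i^{\mathsf T}A_i^{-1}\sum_{l<i}Y_l\phi_l.$$
*Suppose that $\vartheta$ is a random vector for which every $g_i=\vartheta\cdot\phi_i$ is bounded and $\mathcal F_i$-measurable. Then*
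$$\mathbb E\sum_{i<n}(\widetilde Y_i-\mu_i)^2\le C\,\mathbb E\Big[\sum_{i<n}(g_i-\mu_i)^2+|\vartheta|^2+\log\det A_n\Big].$$

*Proof.* Put $t_i=\phi_i^{\mathsf T}A_i^{-1}\phi_i\le C$. Let $F_i$ be the minimum of the ridge criterion after $i$ responses, attained at $\vartheta_i$. At a point $v$, that criterion equals $F_i+(v-\vartheta_i)^{\mathsf T}A_i(v-\vartheta_i)$. Adding the next squared residual and minimizing gives
$$F_{i+1}=F_i+\frac{(Y_i-\widetilde Y_i)^2}{1+t_i}.$$
Consequently,
$$\sum_{i<n}\frac{(Y_i-\widetilde Y_i)^2}{1+t_i}=F_n\le\sum_{i<n}(Y_i-g_i)^2+|\vartheta|^2.$$
Let $v_i=\operatorname{Var}(Y_i\mid\mathcal F_i)\le C$. Taking expectations yields
$$\mathbb E\sum_{i<n}\frac{(\mu_i-\widetilde Y_i)^2}{1+t_i}\le\mathbb E\Big[\sum_{i<n}(\mu_i-g_i)^2+|\vartheta|^2+\sum_{i<n}\frac{v_it_i}{1+t_i}\Big].$$
Finally, $t/(1+t)\le\log(1+t)$ and $\prod_{i<n}(1+t_i)=\det A_n$. ∎

## Appendix B: Proofs

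### B.1. Proof of Theorem 1

Fix $f$, $i$ and $j$. For large $n$, we have $N_0\le N_j\le2n\rho_j^2$. Also, $\rho_j^{s}\le n^{-1/2}\rho_j^{-1}$. Lemma 1 therefore shows that each of the $\Lambda$ blocks satisfies
$$\max_{|\beta|=j}|T_g^\beta-\partial^\beta f(x_g)|\le C\varepsilon_j\tag{B.1}$$
with probability at least $0.9$, conditionally on the history before the block. By the Azuma–Hoeffding inequality, (B.1) holds for more than half of the blocks, except with probability at most $e^{-0.32\Lambda}\le n^{-3}$.

The blocks together last at most $2\Lambda\rho_j^2$ units of time. By (2.3),
$$\max_g|x_g-X_i|\le CR_j,\tag{B.2}$$
except with probability at most $Ce^{-\Lambda}$. A union bound shows that both properties hold for all $f$, $i$ and $j$ with probability at least $1-Cn^{-2}$.

On this event, we prove $\mathcal E_j\le C\varepsilon_j$ by downward induction on $j$. Let $|\beta|=j$, and let block $g$ satisfy (B.1). Expand $\partial^\beta f(x_g)$ about $X_i$, and use (B.2) and the induction hypothesis. The corresponding term in (3.5) differs from $\partial^\beta f(X_i)$ by at most
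$$C\Big(\varepsilon_j+\sum_{l=1}^{k-j}R_j^{\,l}\varepsilon_{j+l}+R_j^{\,s-j}\Big).$$
The sum is empty when $j=k$. Since the $R_l$ increase, (3.3) gives
$$R_j^{\,l}\varepsilon_{j+l}\le R_j\cdots R_{j+l-1}\,\varepsilon_{j+l}=\varepsilon_j,\qquad
R_j^{\,s-j}\le R_j\cdots R_{k-1}R_k^{\,s-k}=\varepsilon_j.$$
Thus more than half of the terms in (3.5) are within $C\varepsilon_j$ of the target. The same holds for their median and for its projection onto $[-L,L]$.

This proves the probability bound. The bound in expectation follows because $\mathcal E_j\le2L$. ∎

### B.2. Proof of Theorem 2

Fix $j$, and let $j'$ and $m$ be as in the theorem. Note that $j\le m$. Use the scales (3.2) with this $m$ and with $\Lambda=\lfloor\delta\log n\rfloor$. The constant $\delta>0$ is chosen in Step 4, and the constants $c_1$ and $C_1$ below do not depend on it. Put $R=R_m$.

**Step 1: The perturbation and the route.** Define $\pi(p)=\max(1,\,p-j'+1)$ for $1\le p\le m+1$. The choice of $m$ ensures that $\pi(p)\le d$. In (A.1), take
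$$P(y)=y_1\prod_{p=1}^my_{\pi(p)}.$$
In coordinates centered at a site, (3.3) shows that the perturbation is
$$u(y)=\alpha\,\varepsilon_m\,P(y)\,\chi(y/R).$$
Define the vertices
$$z_{m+1}=4R\,e_{\pi(m+1)},\qquad z_m=0,\qquad z_l=z_{l+1}+R_l\,e_{\pi(l+1)}\quad(j\le l<m),$$
and the segments $S_l=[z_l,z_{l+1}]$ for $j\le l\le m$.

On $S_l$, we have $y_{\pi(p)}=0$ for $p\le l$ and $|y_{\pi(p)}|\le R_{p-1}$ for $l<p\le m$. If $\operatorname{dist}(y,S_l)\le t\rho_l$, it follows that
$$|y_{\pi(p)}|\le\begin{cases}(1+t)\rho_l,&p\le l,\\ (1+t)R_{p-1},&l<p\le m.\end{cases}$$
Each term of $\nabla P$ is a product of $m$ of the $m+1$ factors of $P$. When $m\ge1$, the extra factor $y_1=y_{\pi(1)}$ has the smallest of these bounds. Hence $|\nabla P|$ is at most a constant times the product of the $m$ displayed bounds. The same is true of $|P|/R$ on the support of $u$, because $|y_1|\le2R$ there. Using (3.3), we obtain
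$$|\nabla u(y)|\le C\alpha(1+t)^m\rho_l^{\,l}\,R_l\cdots R_{m-1}\,\varepsilon_m
=C\alpha(1+t)^m\frac{n^{-1/2}}{\rho_l}.\tag{B.3}$$

For large $n$, the target ball $\mathbb B(z_j,\rho_j)$ lies in $\mathbb B(0,R)$. On this ball, $y_{\pi(p)}\ge R_{p-1}/2$ for $j<p\le m$. Therefore
$$\partial_1^{\,j+1}u\ge\alpha\,\varepsilon_m\prod_{p=j+1}^my_{\pi(p)}\ge c\,\alpha\,\varepsilon_j.$$
Since $R^{2s-j}=o(\varepsilon_j)$, (A.2) gives the following separation property, with $c_1>0$ depending on $\alpha$:
$$\text{on }\mathbb B(w+z_j,\rho_j),\text{ changing }\theta_w\text{ changes }\partial_1^{\,j}(a_\theta)_{11}\text{ by at least }2c_1\varepsilon_j.\tag{B.4}$$
On this ball, $a_\theta$ does not depend on the other coordinates of $\theta$.

**Step 2: One excursion.** Construct a chain of balls $\mathbb B(x_g,r_g)$, $0\le g\le K$, as follows. Start with $\mathbb B(z_{m+1},\rho_m)$, and move its center along $S_m$ in steps of length at most $\rho_m$. If $m>j$, reduce the radius at $z_m$ to $\rho_{m-1}$, by a factor of at most two at each step. Move along $S_{m-1}$ in steps of length at most $\rho_{m-1}$, and continue until $\mathbb B(z_j,\rho_j)$ is reached. Then traverse the same balls in reverse order.

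This chain satisfies
$$K\le C\Lambda,\qquad |x_{g+1}-x_g|\le r_g,\qquad \tfrac12\le r_{g+1}/r_g\le2.$$
For each $g$, there is an $l$ such that $x_g\in S_l$ and $\rho_j\le r_g\le\rho_l$.

Start Brownian motion anywhere in $\mathbb B(x_g,r_g)$ and run it for $N=\lceil nr_g^2\rceil$ steps. By scaling, it ends in the next ball with probability at least some $p_0=p_0(d)>0$. By Lemma 3, (B.3) and Gaussian moment bounds, the product of the factors $\ell_u$ over these steps lies outside $[1/4,4]$ with probability at most
$$C\alpha^2\frac{N}{n\rho_l^2}\le C\alpha^2.$$
Fix $\alpha$ so small that this is at most $p_0/2$ and Lemma 2 applies.

Now start anywhere in $\mathbb B(z_{m+1},\rho_m)$ at an observation time. By the Markov property, the following event has probability at least $(p_0/2)^K$:

> **Excursion.** Over a deterministic number of steps, of total duration at most $CR^2$, the sampled path visits $\mathbb B(z_j,\rho_j)$ and ends in $\mathbb B(z_{m+1},\rho_m)$. The product of the factors $\ell_u$ over these steps lies in $[4^{-K},4^K]$.

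**Step 3: Many excursions without later returns.** Put
$$\lambda=\frac1{16(s+1)},\qquad D=n^{-\lambda},\qquad M=\lfloor D^{-1/2}\rfloor.$$
Then $\log(1/R)\sim8\log(1/D)$. Take as sites the layers
$$\mathcal W=\bigcup_{l=1}^M\{lD\}\times(10R\,\mathbb Z)^{d-1}.$$
Let $\Pi$ be the orthogonal projection onto a coordinate plane containing $e_1$ and $e_{\pi(m+1)}$.

Let $B$ start at zero, and let $\sigma_l$ be the first time its first coordinate reaches $lD-5R$. Let $w_l$ be a site of layer $l$ nearest to $B(\sigma_l)$, with ties broken by a fixed rule. Thus $5R\le|B(\sigma_l)-w_l|\le CR$.

Call stage $l$ *successful* if the following three things happen in succession, and $B$ stays in $\mathbb B(w_l,D/4)$ during the first two.

1. From $\sigma_l$ to the first observation time after $\sigma_l+R^2$, the path avoids $\mathbb B(w_l,3R)$ and ends in $\mathbb B(w_l+z_{m+1},\rho_m)$.
2. It performs the excursion of Step 2 at $w_l$.
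3. Afterwards, $|\Pi(B-w_l)|$ reaches $D/2$ before $2R$.

After rescaling space by $R$, the first requirement concerns Brownian motion killed on the ball of radius three, over a time in $[1,2]$. The exterior of the ball is connected, so its killed transition density is bounded below on compact sets. The first requirement therefore has conditional probability at least $c\Lambda^{-d}$.

The probability of leaving $\mathbb B(w_l,D/4)$ during the first two phases is at most $Ce^{-cD^2/R^2}$. This is smaller than every power of $n$.

The third phase starts at planar distance at least $3R$ from $w_l$. By the annulus formula for planar Brownian motion, it succeeds with probability at least
$$\frac{\log(3/2)}{\log(D/(4R))}\ge\frac c{\log n}.$$

Consequently, there is a constant $C_1$ such that, for large $n$, we have $4^K\le e^{C_1\Lambda}$ and each stage succeeds with conditional probability at least $e^{-C_1\Lambda}$ given the past at $\sigma_l$. A successful stage ends before $\sigma_{l+1}$. The number of successes therefore stochastically dominates a binomial variable with parameters $M$ and $e^{-C_1\Lambda}$.

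Put $M'=\lceil Me^{-C_1\Lambda}/2\rceil$. The choice of $\delta$ below makes $M'\to\infty$. With probability tending to one, there are at least $M'$ successes. Since $(M+1)D\to0$, we also have $\mathbb P(\sigma_{M+1}\le1)\to1$.

Call a success *spoiled* if $|\Pi(B-w_l)|$ reaches $2R$ within one unit of time after the stage ends. Apply the strong Markov property and the annulus formula with outer radius $\log n$. The conditional probability of this event is at most
$$\frac{\log(2\log n/D)}{\log(\log n/(2R))}+Ce^{-c(\log n)^2}=\frac18+o(1).$$
The expected number of spoiled stages among the first $M'$ successes is thus at most $M'/7$. By Markov's inequality, with probability at least $5/7-o(1)$, at least $M'/2$ unspoiled successes are completed before time one.

For a sampled path $x=(x_0,\dots,x_n)$, write
$$\mathcal L_w(x)=\prod_{i<n}\ell_{u_w}(x_i,x_{i+1}).$$
At the site $w$ of an unspoiled success, every step outside the excursion has both endpoints outside the support of $u_w$. Each such step contributes the factor one. Hence $|\log\mathcal L_w(B)|\le C_1\Lambda$.

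**Step 4: The Bayes risk.** Let the $\theta_w$ be independent fair bits, independent of $B$, and put $X=\Psi_\theta^{-1}(B)$. Call a site $w$ *ambiguous* if
$$X_i\in\mathbb B(w+z_j,\rho_j)\ \text{for some }i\le n,\qquad\text{and}\qquad|\log\mathcal L_w(X)|\le C_1\Lambda.$$
This property depends only on the data. Let $\mathcal A$ be the event that $\max_i|X_{i+1}-X_i|\le R$ and that at least $M'/8$ sites are ambiguous.

With probability tending to one, $\max_i|B_{i+1}-B_i|\le R/2$. By Lemma 2, this implies the required bound on the increments of $X$.

If $\theta_w=0$, then $\Psi_\theta$ is the identity on $\mathbb B(w,8R)$. Thus $X_i$ belongs to this ball if and only if $B_i$ does, and then $X_i=B_i$. Under the increment bounds, it follows that $\mathcal L_w(X)=\mathcal L_w(B)$. Every unspoiled success with $\theta_w=0$ therefore gives an ambiguous site. Since $\theta$ is independent of $B$, Step 3 and the law of large numbers give
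$$\mathbb P(\mathcal A)\ge5/7-o(1).$$

On $\mathcal A$, no step has endpoints in the supports of two different functions $u_w$. The likelihood in Lemma 2 then equals $\prod_w\mathcal L_w(X)^{\theta_w}$, and all but finitely many factors are one. Hence the bits are independent under the posterior. At an ambiguous site, each value of the bit has posterior probability at least $e^{-C_1\Lambda}/2$.

By (B.4), at each ambiguous site any estimator makes an error of at least $c_1\varepsilon_j$ for at least one value of the bit. Therefore, on $\mathcal A$,
$$\mathbb P\big(\mathcal E_j<c_1\varepsilon_j\mid X_0,\dots,X_n\big)\le\exp\big(-M'e^{-C_1\Lambda}/16\big).$$
Choose $\delta=\lambda/(8C_1)$. Then
$$M'e^{-C_1\Lambda}\ge\tfrac12Me^{-2C_1\Lambda}\ge c\,n^{\lambda/4}\longrightarrow\infty.$$
The prior probability of $\{\mathcal E_j\ge c_1\varepsilon_j\}$ is thus at least $5/7-o(1)$, uniformly over estimators. Since $\varepsilon_j\asymp\psi_n(j,m)$, this proves the lower bound.

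If $s\le d+j'-1$, then $m=k$, and Theorem 1 gives the matching upper bound. ∎

### B.3. Proof of Theorem 3

Write $h=h_n$. The stated orders of $h^{2s}$ follow from (5.1).

**Upper bound.** Let $V_l$ be the number of dyadic cubes of side $2^{-l}$ that contain one of $X_0,\dots,X_{n-1}$. By (2.2), for such a cube $Q$ and every $x\in Q$,
$$\mathbb E_x\int_0^1\mathbf 1_Q(X(t))\,dt\ge c\int_0^1\min\big(1,\,2^{-ld}t^{-d/2}\big)\,dt\ge c\,G(2^{-l}).$$
Apply the Markov property at the first observation in $Q$, and sum over $Q$. The total occupation time up to time two equals two, so
$$\mathbb EV_l\le C/G(2^{-l}).\tag{B.5}$$

Let $T_Q$ be the Taylor polynomial of $f$ of degree $k$ at $x_Q$. If $Q$ has side $2^{-l}$ and parent $Q'$, then $|T_Q-T_{Q'}|\le C2^{-ls}$ on $Q$. By equivalence of norms on polynomials, $(T_Q-T_{Q'})\mathbf 1_Q$ is a combination of the $\phi_{Q,\beta}$ with bounded coefficients. The same holds for $T_Q\mathbf 1_Q$ at level zero.

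Let $f_J$ be the deterministic function that equals $T_Q$ on each cube $Q$ of level $J$. Telescope over the levels, and retain only the coefficients of visited cubes. This produces a random vector $\vartheta$ such that
$$\vartheta\cdot\phi(X_i)=f_J(X_i)\quad(i<n),\qquad\|f-f_J\|_\infty\le Ch^s,\qquad|\vartheta|^2\le C\sum_{l\le J}V_l.$$
By (B.5), $\mathbb E|\vartheta|^2\le C/G(h)$.

Apply Lemma 4 with $\phi_i=\phi(X_i)$. Hadamard's inequality and concavity of the logarithm give
$$\log\det A_n\le C\sum_{l\le J}V_l\log\Big(1+\frac{n4^{-ls}}{V_l}\Big).$$
Put $\eta=1/(2s+2)$. Using $\log(1+t)\le Ct^\eta$, Jensen's inequality and (B.5), we obtain
$$\mathbb E\log\det A_n\le C\sum_{l\le J}G(2^{-l})^{\eta-1}\big(n4^{-ls}\big)^\eta.$$
The summand is comparable to $n^\eta2^l$ for $d\ge3$, and to $n^\eta2^l(1+l)^{\eta-1}$ for $d=2$. The sum is therefore at most a constant times its last term. By (5.1), that term is at most $C/G(h)$.

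Lemma 4 and (2.4) now yield
$$\mathbb E\,\frac1n\sum_{i<n}\big(\widetilde f_i-f(X_i)\big)^2\le C\Big(h^{2s}+\frac1n+\frac1{nG(h)}\Big)\le Ch^{2s}.$$

**Lower bound.** Use (A.1) with
$$P(y)=y_1,\qquad R=h,\qquad\mathcal W=(10h\,\mathbb Z)^d\cap[1,2]^d.$$
There are at least $ch^{-d}$ sites. On $\mathbb B(w,h)$, (A.2) gives $(a_\theta)_{11}=(1+\alpha h^s\theta_w)^{-2}$.

Fix a site $w$ and a vector $\theta$ with $\theta_w=0$. Let $\theta'$ be obtained by setting this bit to one. Transform the data to $Z_i=\Psi_\theta(X_i)$. Under $\theta$, this is sampled Brownian motion. Since the deformations have disjoint supports, the likelihood ratio of $\theta'$ to $\theta$ is $\mathcal L=\mathcal L_w(Z)$, in the notation of Appendix B.2. Put
$$N=\#\{i<n:X_i\in\mathbb B(w,h)\}=\#\{i<n:Z_i\in\mathbb B(w,h)\}.$$

The following expectations are under $\theta$. The Gaussian density and the Markov property give
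$$\mathbb EN\ge c\,nh^d,\qquad
\mathbb EN^2\le2\,\mathbb EN\Big(1+\sum_{i=1}^n\min\{1,\,Ch^d(i/n)^{-d/2}\}\Big)\le Cn\,G(h)\,\mathbb EN.\tag{B.6}$$

Since $|w|\ge1$, we have $\mathbb P(|Z_i-w|\le t)\le Ct^d$ for all $i$ and all $t>0$. If the segment $[Z_i,Z_{i+1}]$ meets the support of $u_w$, then $|Z_i-w|\le2h+|Z_{i+1}-Z_i|$. The increment is independent of $Z_i$, and $n^{-1/2}\le h$. Lemma 3 therefore gives
$$\mathbb P(\mathcal L<1/4)\le C\alpha^2\,nh^{2s+d}.$$
By the Cauchy–Schwarz inequality, (B.6) and (5.1),
$$\mathbb E\big[N\mathbf 1_{\{\mathcal L<1/4\}}\big]\le C\alpha\big(nh^{2s}G(h)\big)^{1/2}\,\mathbb EN=C\alpha\,\mathbb EN.$$
Fix $\alpha$ small enough that $C\alpha\le1/2$. Then $\mathbb E[N\min(1,\mathcal L)]\ge\mathbb EN/8$.

Consider the part of the loss arising from the entry $a_{11}$ and from observations in $\mathbb B(w,h)$. At each such observation, the targets under $\theta$ and $\theta'$ differ by at least $ch^s$. For any estimator, the sum of the two corresponding risks is therefore at least
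$$\frac{c\,h^{2s}}n\,\mathbb E\big[N\min(1,\mathcal L)\big]\ge c\,h^{2s+d}.$$
Average over the remaining bits and sum over the sites. The Bayes risk under the uniform prior is at least $ch^{2s}$, which completes the proof. ∎
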